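# Planar fibers and Seifert fibered Dehn filling

Claude

*Autonomous unpublished manuscript*

## Introduction

Suppose that a hyperbolic knot manifold $M$ has a reducible filling $M(\beta)$ and a Seifert fibered filling $M(\alpha)$. Boyer, Culler, Shalen and Zhang showed that $\Delta(\alpha,\beta)\le 6$ in [2], and that $\Delta(\alpha,\beta)\le4$ in [3]. Both results leave out the cases $M(\beta)\cong S^2\times S^1$ and $M(\beta)\cong P^3\#P^3$. There a reducing sphere may meet $M$ in a fiber or a semi-fiber, and the characteristic subsurfaces on which the proofs depend never shrink. This paper treats the two missing cases.

The first case concerns surgery on knots in $S^2\times S^1$. For a general Seifert fibered surgery on such a knot, the best published bound appears to be the universal bound $8$ of Lackenby and Meyerhoff [15]. Dunfield's census [9] contains only distance $1$. One therefore expects these surgeries to be integral, as is conjectured for knots in $S^3$. We prove this apart from one family of base orbifolds at distance $2$.

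**Theorem 6.1.** *Let $M$ be the exterior of a hyperbolic knot in $S^2\times S^1$, with meridian $\beta$. If $M(\alpha)$ is Seifert fibered, then $\Delta(\alpha,\beta)\le1$, unless $\Delta(\alpha,\beta)=2$ and, for some $k\geq2$, the knot is a braid with $3k$ strands and $M(\alpha)$ has base orbifold $S^2(3,3,2k-1)$.*

We have not been able to decide whether the last alternative occurs; Remark 5.5 explains the obstacle. It does not affect the following consequence, whose bound is sharp.

**Corollary 6.3.** *Every non-hyperbolic surgery on a hyperbolic knot in $S^2\times S^1$ has distance at most $2$ from the meridian.*

In the second case there is no exception. Theorem 6.2 says that if $M(\beta)\cong P^3\#P^3$ and $M(\alpha)$ is small Seifert, then $\Delta(\alpha,\beta)\le1$. It is conjectured in [3, Conjecture 1.8] that every filling at distance greater than $3$ from a reducible one is hyperbolic. Corollary 6.4 proves this for all non-strict reducing slopes, and removes the strictness hypothesis from the bound $4$ of [3].

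We now sketch the proof of Theorem 6.1. Known results reduce it to the case where $M$ fibers with a planar fiber $F$. Say that $F$ has $m$ boundary components, and put $\Delta=\Delta(\alpha,\beta)\ge2$. A $d$-dimensional representation of $\pi_1(M(\alpha))$ gives a twisted Alexander polynomial of $M$, of degree $d(m-2)$. In Section 2 the Seifert structure is used to compute its values at all $m\Delta$-th roots of unity. For $d\le2$ there are more values than coefficients. In Sections 3 and 4 we deduce that the base orbifold is $S^2(l,l,c)$, and that the core of the filling is homotopic to a power of the third exceptional fiber.

These conclusions are not contradictory. They hold for surgeries on cables of torus knots in $S^2\times S^1$, which give Seifert fibered manifolds at every distance. Hyperbolicity is used in Section 5, where we study the projection of $F$ to a cover of the base orbifold. We show that this map pinches a system of curves and that the system is unique up to isotopy. The monodromy must preserve it, so $M$ contains an essential torus.

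Reidemeister torsion has been used to obstruct Seifert fibered surgeries by Kadokami [13] and, with non-abelian coefficients, by Kitayama [14]. The principle that a filling determines the torsion of an exterior of small genus is familiar from lens space surgery; see Rasmussen [18]. The Dirichlet character argument in Section 3 is adapted from the proof of Franz's independence lemma, and the normal form in Section 5 goes back to Kneser (see [10]). The core of $M(\alpha)$ has rational genus less than $1/4$, so our results are related to those of Baker [1] for lens spaces, and of Calegari and Gordon [7] for rational genus less than $1/402$.

## 1. Terminology and notation

**1.1.** A *hyperbolic knot manifold* is a compact orientable $3$-manifold with torus boundary whose interior has a complete hyperbolic metric of finite volume. A boundary slope is *strict* if it is the slope of an essential surface that is neither a fiber nor a semi-fiber. A manifold is *small Seifert* if it is Seifert fibered over $S^2$ with exactly three exceptional fibers. The group of complex $n$-th roots of unity is denoted by $C_n$.

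**1.2.** We use the following results about a hyperbolic knot manifold $M$.

(a) If $\pi_1(M(\beta))$ is cyclic, and $M(\alpha)$ is Seifert fibered but not small Seifert, then $\Delta(\alpha,\beta)\le1$ [6, Theorem 1.5(1)].

(b) If $M(\beta)$ is reducible and $\pi_1(M(\alpha))$ is finite, then $\Delta(\alpha,\beta)\le1$ [5, Theorem 1].

(c) If $M(\beta)$ is $S^2\times S^1$ or $P^3\#P^3$, $M(\alpha)$ is small Seifert, and $\Delta(\alpha,\beta)\ge2$, then $\beta$ is not strict. This is [3, Propositions 3.1 and 3.5], which rest on [4], [8] and [11].

In the situation of (c), a minimal reducing sphere meets $M$ in a planar surface with at least four boundary components. It is a fiber if $M(\beta)\cong S^2\times S^1$, and a semi-fiber otherwise.

**1.3.** Let $Y$ be small Seifert, with base orbifold $S^2(a_1,a_2,a_3)$. We write $h\in\pi_1(Y)$ for the regular fiber and $q_1,q_2,q_3$ for the exceptional fibers. We shall invert these elements when convenient, so that $q_i^{a_i}=h^{\pm1}$. Any two of the $q_i$ generate $\pi_1(Y)$. The triangle group $\pi_1(Y)/\langle h\rangle$ is denoted by $\Gamma_0$. If $H_1(Y)$ is finite, the linking number of $q_1$ and $q_3$ is $\pm a_2/|H_1(Y)|$, and similarly for the other pairs.

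**1.4.** *Hypotheses.* Throughout Sections 2–5 we assume the following.

- $M$ is a hyperbolic knot manifold that fibers over the circle. The fiber $F$ is planar, with $m\ge4$ boundary components of slope $\beta$, and the monodromy is $\varphi$.
- $Y=M(\alpha)$ is small Seifert, with infinite fundamental group.
- $\Delta=\Delta(\alpha,\beta)\ge2$.

Set $N=m\Delta$. Since $\varphi$ permutes the components of $\partial F$ cyclically, $H_1(M)\cong\mathbb Z\oplus\mathbb Z/m$, and the class $b$ of $\beta$ generates the torsion subgroup. Thus $H=H_1(Y)$, which we write multiplicatively, has order $mN$. The fibration induces a surjection $\pi_1(Y)\to\mathbb Z/N$, written $\gamma\mapsto\bar\gamma$. Its kernel is the image of $\pi_1(F)$, and its kernel on $H$ is $\langle b\rangle$.

Let $u\in\pi_1(Y)$ be the core of the filling solid torus, with either orientation. Then $\beta=u^{\pm\Delta}$ in $\pi_1(Y)$. The element $\bar u$ has order $\Delta$, and $u$ has order $N$ in $H$.

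## 2. Torsion

**2.1.** A *representation* will mean an irreducible complex representation $V$ of $\pi_1(Y)$, of dimension $d=1$ or $2$. We write $\det(1-\gamma)$ for $\det(1-V(\gamma))$, and similarly for other expressions. The one-dimensional representations form the character group $\hat H$. For $\omega\in\hat H$ we call $V\otimes\omega$ a *twist* of $V$.

We identify $\zeta\in C_N$ with the character $\gamma\mapsto\zeta^{\bar\gamma}$. These are exactly the characters trivial on $b$. All other representations are called *generic*.

Suppose that $d=2$. Then $h$ acts by a root of unity $\eta$, and each $q_i$ has two distinct eigenvalues, both roots of unity. Moreover $\operatorname{tr}\gamma/\sqrt{\det\gamma}$ is real for every $\gamma$. Indeed, this is true for the three standard generators of $\Gamma_0$, and the other normalized traces are integral polynomials in these three.

Since $H^2(Y;\mathbb C^*)=0$, every irreducible homomorphism $\Gamma_0\to PSL_2(\mathbb C)$ lifts to a representation. In particular, rotations about the vertices of a hyperbolic triangle with angles $\pi j_i/a_i$ give a representation. The ratio of the eigenvalues of $q_i$ is then $\rho_i^{j_i}$, for a fixed primitive $a_i$-th root of unity $\rho_i$. If all $j_i=1$ we call the representation *Fuchsian*; its projectivization is faithful on $\Gamma_0$.

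**2.2.** Regard $V$ as a representation of $\pi_1(M)$, and let
$$\tau_V(t)=\frac{\det(1-t\varphi_*\mid H_1(F;V))}{\det(1-t\varphi_*\mid H_0(F;V))}$$
be the twisted Alexander function. Then $\tau_{V\otimes\zeta}(t)=\tau_V(\zeta t)$. If $V$ is non-trivial, $\tau_V(1)$ is the Reidemeister torsion of $M$, and it vanishes exactly when $M$ is not $V$-acyclic. For the trivial representation, $\tau(t)=(1-t^m)/(1-t)^2$.

If $V$ is generic then $H_0(F;V)=0$. So $\tau_V$ is a polynomial of degree $d(m-2)$ with constant term $1$. Its leading coefficient is $\kappa_0^d\det(g_0)$, for some $\kappa_0=\pm1$ and $g_0\in H$ independent of $V$. This is because the Fox Jacobian of a free group automorphism is a product of elementary matrices and diagonal matrices with entries $\pm\gamma$.

**Lemma 2.3.** *Let $R$ be the Laurent polynomial $(1-h)/(1-q_3)$ in $q_3$. There exist $\kappa=\pm1$ and $g\in H$ such that every non-trivial representation satisfies*
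$$\tau_V(1)\det(1-q_1)\det(1-q_2)=\kappa^d\det(g)\det(1-u)\det(R).\tag{2.3.1}$$

*Proof.* Suppose that $\det(1-q_1)=0$. Then $h$ acts trivially, and $R$ acts as $\pm a_3$ times the projection onto the fixed space of $q_3$. This map is singular, because $q_1$ and $q_3$ generate $\pi_1(Y)$ and $V$ is non-trivial. So both sides vanish. The same applies to $q_2$.

Suppose that $\det(1-u)=0$. Then $H^0(\partial M;V)\ne0=H^0(M;V)$. By duality $M$ is not acyclic, and again both sides vanish.

Otherwise the solid tori around $u$, $q_1$ and $q_2$ are acyclic, as are their boundaries. Let $A$ be the exterior of $q_1\cup q_2$ in $Y$. Then $\pi_1(A)=\langle q_3,x\mid[q_3^{a_3},x]\rangle$, and Fox calculus shows that $A$ has torsion $\det(R)$. The formula follows by computing the torsion of $Y$ from $M$ and from $A$, using multiplicativity [19]. We can use the same cell structures for all $V$, so the indeterminacy has the stated form. $\square$

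The lemma holds for any numbering of the $q_i$. Inverting $u$, $h$ or a $q_i$ changes only $\kappa$ and $g$. For $\zeta\in C_N-C_m$ it gives
$$(1-\zeta^m)\prod_{i=1}^3(1-\zeta^{\bar q_i})=\kappa\zeta^{\bar g}(1-\zeta)^2(1-\zeta^{\bar u})(1-\zeta^{\bar h}).\tag{2.3.2}$$

## 3. The homology classes of the fibers

Set $l=\gcd(\bar h,m)$ and $k=m/l$.

**Lemma 3.1.** *After renumbering, each of $\bar q_1$ and $\bar q_2$ generates $\mathbb Z/N$, and each of $\bar q_3$ and $\bar h$ generates $l\mathbb Z/N$.*

*Proof.* Write $(a)=\gcd(a,m)$ and $g_i=(\bar q_i)$. The $g_i$ divide $l$. They are pairwise coprime, since any two of the $\bar q_i$ generate $\mathbb Z/N$.

Let $p$ be a prime dividing $\Delta$, and let $S$ be the set of $\zeta$ for which $\zeta^m$ has order $p$. We have
$$\prod_{\zeta^m=s}(1-\zeta^a)=(1-s^{a/(a)})^{(a)}.$$
So either $\prod_S(1-\zeta^a)=p^{(a)}$, or exactly $(p-1)(a)$ of its factors vanish.

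Suppose that $\zeta^{\bar h}=1$ for some $\zeta\in S$. By (2.3.2), every such $\zeta$ satisfies $\zeta^{\bar q_i}=1$ for some $i$. This forces $p\mid\bar q_i$, so the index is always the same, say $i=3$. Counting solutions gives $g_3=l$, and hence $g_1=g_2=1$.

Now multiply the absolute values in (2.3.1) over $S$. The numbers $\zeta^{\bar h}$ and $\zeta^{\bar q_3}$ take the same values with the same multiplicities. So the only contribution from $R$ comes from the $(p-1)l$ points where $\zeta^{\bar h}=1$. We obtain $p^m=p^m a_3^{(p-1)l}$, which is impossible.

Thus $\zeta^{\bar h}\ne1$ on $S$, for every $p$. It follows that $\gcd(\bar h,N)=l$ and $\gcd(\bar q_i,N)=g_i$. Multiplying (2.3.2) over $S$ gives $g_1+g_2+g_3=l+2$. Since $g_1g_2g_3\le l$, two of the $g_i$ equal $1$ and the third equals $l$. $\square$

**Lemma 3.2.** *After renumbering and inverting, $\bar q_1=\bar q_2=1$. If $k=1$ then $\bar g\equiv0\pmod m$. If $k\ge2$ we may also take $\bar u=m$ and $\bar q_3=\bar h$.*

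*Proof.* Let $\zeta$ be a primitive $N$-th root of unity.

*Case 1: $l\ge2$.* The number
$$E=\kappa\zeta^{\bar g}\frac{(1-\zeta^{\bar u})(1-\zeta^{\bar h})}{(1-\zeta^m)(1-\zeta^{\bar q_3})}$$
is an algebraic unit, since the roots of unity above and below have matching orders. For $\xi\in C_l$, equation (2.3.2) gives
$$(1-(\zeta\xi)^{\bar q_1})(1-(\zeta\xi)^{\bar q_2})=E\,\xi^{\bar g}(1-\zeta\xi)^2.$$
Compare the coefficients of the character $\xi^{\bar g+1}$ of $C_l$. On the right we get $-2\zeta E$. On the left we get a sum of at most two roots of unity. Two terms occur only for the pair $1,\zeta^{\bar q_1+\bar q_2}$ or the pair $-\zeta^{\bar q_1},-\zeta^{\bar q_2}$.

Hence every conjugate of $E$ has modulus at most $1$. As $E$ is a unit, $|E|=1$, so two terms occur and they are equal. Thus $\bar q_1=\pm\bar q_2$ and $|1-\zeta^{\bar q_1}|=|1-\zeta|$. We may therefore take $\bar q_1=\bar q_2=1$.

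Now (2.3.2) reads
$$(1-\zeta^m)(1-\zeta^{\bar q_3})=\kappa\zeta^{\bar g}(1-\zeta^{\bar u})(1-\zeta^{\bar h}).$$
Replace $\zeta$ by $\zeta\xi$, with $\xi\in C_m$, and compare coefficients again. If $k=1$ we find $\bar g\equiv0\pmod m$. If $k\ge2$, each side has two terms, and we find $|1-\zeta^m|=|1-\zeta^{\bar u}|$. Then also $|1-\zeta^{\bar q_3}|=|1-\zeta^{\bar h}|$. So $\bar u=\pm m$ and $\bar q_3=\pm\bar h$.

*Case 2: $l=1$.* Here $\bar h$ and all the $\bar q_i$ are units modulo $N$. We first show that $\bar u=\pm m$. Put $s=\zeta^m$ and $\epsilon=(1-\zeta^{\bar u})/(1-s)$, a unit of $\mathbb Z[s]$. In $\mathbb Z[s][t]/(t^m-s)$ we have
$$A=\kappa\epsilon\, t^{\bar g}B,\qquad A=\prod_i(1-t^{\bar q_i}),\qquad B=(1-t)^2(1-t^{\bar h}).$$
Expand $A$ and $B$ in the basis $1,t,\dots,t^{m-1}$.

At least two coefficients of $A$ are roots of unity, because at least two of its eight exponents are unrepeated modulo $m$. To see this, suppose first that no two of the $\bar q_i$ agree up to sign modulo $m$. Then at most one pair of exponents coincide. Otherwise, after changing signs and multiplying by a unit modulo $m$, the exponents are $0,1,1,2,q,q+1,q+1,q+2$ with $1\le q<m/2$. Here $0$ and $q+2$ are unrepeated.

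We may assume that the residue of $\bar h$ modulo $m$ is less than $m/2$. According as it is $1$, $2$ or larger, the coefficients of $B$ are
$$(1,-2-\sigma,1+2\sigma,-\sigma),\qquad(1,-2,1-\sigma,2\sigma,-\sigma),\qquad(1,-2,1,-\sigma,2\sigma,-\sigma),$$
where $\sigma$ is a power of $s$. The numbers $2+\sigma$ and $1+2\sigma$ are units only when $\sigma=-1$. So at most one coefficient of $B$ is a unit without being a root of unity. It follows that $|\epsilon|=1$, and hence $\bar u=\pm m$.

Let $\nu$ be the function on $G=(\mathbb Z/N)^*/\{\pm1\}$ given by the formal sum $[\bar q_1]+[\bar q_2]+[\bar q_3]-2[1]-[\bar h]$. We must show that $\nu=0$. By (2.3.2),
$$\sum_a\nu(a)\log|1-\xi^a|=0\qquad(\xi\in C_N-C_m).$$
Let $\chi$ be a non-trivial even primitive Dirichlet character of conductor $f$, and let $f\mid e$. Then
$$\sum_{j\in(\mathbb Z/e)^*}\chi(j)\log|1-\exp(2\pi ij/e)|$$
is a non-zero multiple of $\prod_{p\mid e}(1-\chi(p))$ [20, Theorem 4.9 and §8.1].

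Fix a prime $p\mid\Delta$ and write $N=p^vN_0$ with $p\nmid N_0$. For $f\mid N$ take $e=\operatorname{lcm}(f,p^v)$, which does not divide $m$. We conclude that $\sum_a\nu(a)\bar\chi(a)=0$ unless $\chi(p)=1$. So $\nu$ is invariant under the subgroup $U\subset G$ of classes whose reduction modulo $N_0$ lies in $\langle-1,p\rangle$.

If $U=G$, then $\nu$ is constant with sum zero. If $U\ne G$, then $N_0\ge5$, and $N_0\geq7$ if $p=2$. The order of $U$ is $\frac12p^{v-1}(p-1)\,|\langle-1,p\rangle|$, which is then at least $3$. But $\nu$ is negative at no more than two points. In either case $\nu=0$. $\square$

## 4. The core of the filling

**4.1.** Set $c=a_3$. Since $\bar q_1=\bar q_2=1$, the integer $l$ divides $a_1$ and $a_2$. Let $\Gamma$ be the kernel of $\Gamma_0\to\mathbb Z/l$, and let $f_*\colon\pi_1(F)\to\Gamma$ be the natural surjection. Then $f_*\circ\varphi_*$ differs from $f_*$ by conjugation in $\Gamma_0$. The image of $u$ lies in $\Gamma$.

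For generic $V$ set
$$Q_V(t)=\tau_V(t)\det(1-tq_1)\det(1-tq_2).$$
This is a polynomial of degree $dm$ with constant term $1$. For $\zeta\in C_N$, the value $Q_V(\zeta)$ is the right side of (2.3.1) for $V\otimes\zeta$.

We shall often use the fact that $\hat H$ is not a union of two proper subgroups. We also need the following consequence of 2.2. Suppose that, for some $\gamma\in H$, the leading coefficient of $Q_\omega$ is $-\omega(\gamma)$ for every generic character $\omega$. Then that of $Q_V$ is $\det(\gamma)$ for $d=2$. Indeed, the generic characters generate $\hat H$, and they include both $\omega$ and $\omega^2$ for some $\omega$, so they determine $\kappa_0$ and $g_0$.

**Proposition 4.2.** *We have $k\ge2$.*

*Proof.* Suppose that $k=1$. By Lemma 3.2, $Q_V(\zeta)$ depends only on $\zeta^m$. For $\xi\in C_m$ the polynomial $Q_V(t)-Q_V(\xi t)$ has degree at most $N$ and vanishes on $C_N\cup\{0\}$. So $Q_V$ is a polynomial in $t^m$.

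For $i=1,2$, the polynomial $Q_V$ is divisible by $\det(1-tq_i)$. For $d=1$ this gives $Q_V=1-V(q_i^m)t^m$. The leading coefficient for $d=2$ is therefore $\det(q_i^m)$, and in both dimensions
$$Q_V=\det(1-q_1^mt^m)=\det(1-q_2^mt^m).$$
If $a_1>m$, the triangle with angles $\pi/a_1,\pi/m,\pi/c$ gives a representation in which $q_2^m$ is scalar while $q_1^m$ has distinct eigenvalues. This is impossible. So $a_1=m$, and likewise $a_2=m$.

We may take $h=q_1^m$. Then $Q_V(1)=\det(1-h)$, and the left side of (2.3.1) has this value for non-generic characters too. Hence
$$|\det(1-q_3)|=|\det(1-u)|\quad\text{whenever $h$ acts non-trivially.}\tag{4.2.1}$$

We claim that $u$ has finite order in $\Gamma_0$. The quotient $\Gamma_0/\langle\langle u^\Delta\rangle\rangle$ is cyclic, since $\pi_1(M(\beta))=\mathbb Z$. If $\Gamma_0$ is Euclidean and $u$ is a translation, this quotient surjects onto a group containing $(\mathbb Z/\Delta)^2$, which is impossible.

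Suppose then that $\Gamma_0$ is hyperbolic. By (4.2.1), every character is trivial on one of $h$, $uq_3$ and $uq_3^{-1}$. If a group is a union of three proper subgroups, each has index $2$. Here that would give $u^4=1$ in $H$, whereas $N\ge8$. As $h\ne1$ in $H$, we may assume that $u=q_3$ in $H$.

Take $V$ Fuchsian, choose $y$ with $y^2=\det u=\det q_3$, and write $\operatorname{tr}u=yT_1$ and $\operatorname{tr}q_3=yT_2$. The $T_i$ are real, and (4.2.1) says that
$$|y+\bar y-T_1|=|y+\bar y-T_2|.$$
Twisting by $\omega$ multiplies $y$ by $\omega(u)$ and fixes the $T_i$. At least half of the twists have $h$ acting non-trivially. Among these $y$ takes at least $N/2\geq4$ values, so $y+\bar y$ takes at least two. Hence $T_1=T_2$ and $u$ is elliptic. This proves the claim.

Now $\Gamma$ is the group of a sphere with $m$ cone points of order $c$. Cap off $F$ to form an orbifold $\hat F$ of the same type. By the claim, $f_*$ factors through a surjection $\pi_1^{\rm orb}(\hat F)\to\Gamma$. This is an isomorphism, as $\Gamma$ is Hopfian. So a power of $\varphi$ induces an inner automorphism of $\pi_1^{\rm orb}(\hat F)$, and therefore fixes every essential simple closed curve up to isotopy. Then $M$ contains an essential torus, a contradiction. $\square$

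**4.3.** We now have $\bar u=m$ and $\bar q_3=\bar h$. The order of $\bar h$ is $n=k\Delta$. Thus $h=q_3^{c_0}$, where $c_0=\pm c\equiv1\pmod n$. In particular $c\ge n-1\ge3$.

Define $r$ by $0<r<n$ and $r\bar h=m$. Then $r$ is $k$ times an integer prime to $\Delta$. For $\zeta\in C_N$ write $z=\zeta^{\bar h}$. Then $z$ runs over $C_n$, and $\zeta^m=z^r$.

Suppose that $\Gamma_0$ is Euclidean. Since $n$ is composite, the congruence forces $c=3$ and $k=\Delta=2$. The base orbifold is then $S^2(3,3,3)$ with $l=3$, or $S^2(2,6,3)$ with $l=2$. The second case is impossible, as $|H|=32$ is not divisible by $|H_1(\Gamma_0)|=6$. The first is the case $k=2$ of the alternative allowed in Theorem 6.1. *For the rest of Sections 4 and 5 we assume that $\Gamma_0$ is hyperbolic.*

**Lemma 4.4.** *After inverting $u$, or both $h$ and $q_3$, if necessary, we have $\kappa=1$ and $g=1$. The leading coefficient of $Q_V$ is $(-1)^d\det(uh/q_3)$. Moreover, one of the following holds in $H$.*

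(a) *$h\ne q_3$, $u=q_3^k$ and $\bar h=l$.*

(b) *$h=q_3$ and $u=q_1^m$.*

*Proof.* Equation (2.3.2) says that $\kappa\zeta^{\bar g}=1$ on $C_N-C_m$. If $\Delta\ge3$, taking a primitive $\zeta$ and its square gives $\kappa=1$ and $\bar g=0$. If $\Delta=2$, the only other possibility is $\kappa=-1$ and $\bar g=m$, and inverting $u$ removes it.

Let $\omega$ be a generic character. Put $\mu=\omega(q_3)$, $\theta=\omega(h/q_3)$ and $\upsilon=\omega(u)$. On $C_N$ we have
$$Q_\omega=\omega(g)(1-\upsilon z^r)R(\mu z).$$
Expand the right side in $1,z,\dots,z^{n-1}$. Since $\deg Q_\omega=m<N$, these coefficients are coefficients of $Q_\omega$. Those of $1$ and $z^r$ are its constant and leading coefficients. At most $k-1$ of the other $n-2$ are non-zero, and $k-1<n-2$.

If $\mu^n=1$, then $\theta=1$, and $R(\mu z)=1$ except at $z=\mu^{-1}$, where its value is $c_0\ne1$. Unless $\upsilon=\mu^r$, this makes all the other $n-2$ coefficients non-zero. So $\upsilon=\mu^r$ and $Q_\omega=\omega(g)(1-\upsilon z^r)$.

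If $\mu^n\ne1$, then $R(\mu z)=\theta+(1-\theta)/(1-\mu z)$. The coefficient of $z^i$ in $Q_\omega/\omega(g)$ is
$$\frac{(1-\theta)\mu^i(1-\upsilon\mu^{n-r})}{1-\mu^n}\quad(0<i<r),\qquad\frac{(1-\theta)\mu^i(1-\upsilon\mu^{-r})}{1-\mu^n}\quad(r<i<n).$$
Hence $\theta=1$, or $\upsilon=\mu^r$, or $\upsilon=\mu^{r-n}$. In these three cases the constant coefficient of $Q_\omega/\omega(g)$ is $1$, $1$ and $\theta$ respectively.

Since $Q_\omega(0)=1$, every character is trivial on $g$ or on $gh/q_3$. This includes the non-generic ones, because $\bar g=0$. So one of these two elements is trivial in $H$. Inverting $h$ and $q_3$ replaces $g$ by $gh/q_3$, so we may assume $g=1$.

Now every character satisfies $\theta=1$ or $\upsilon=\mu^r$. Thus $h=q_3$ or $u=q_3^r$ in $H$. In both cases the leading coefficient of $Q_\omega$ is $-\upsilon\theta$, and the assertion about $Q_V$ follows from 4.1.

If $h=q_3$, then $Q_\omega=1-\upsilon t^m$. This vanishes at $\omega(q_1)^{-1}$ for every generic $\omega$, which gives (b).

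If $h\ne q_3$, choose $\omega$ with $\theta\ne1$. The coefficients of $1,z,\dots,z^r$ are all non-zero, so $r=k$. Moreover, the residues $i\bar h$ for $0\le i\le k$ are exactly $0,l,\dots,kl$. Write $\bar h=jl$ with $0<j<k$. Since $k+j<n$, the progression $0,j,2j,\dots$ cannot wrap around modulo $n$ while staying in $[0,k]$. So $j=1$, which gives (a). $\square$

**Lemma 4.5.** *We may assume that $u=q_3^k$ in $H$ and that $\bar h=l$. If $d=2$ and the eigenvalues $\mu,\mu'$ of $q_3$ have ratio of order $c$, then $u$ has eigenvalues $\mu^k,\mu'^k$.*

*Proof.* We may assume that $2r\le n$. In case (a) we have $r=k$. In case (b), inverting $h$ and $q_3$ replaces $r$ by $n-r$ and preserves the conclusions of Lemma 4.4.

Let $V$ be as in the statement; the Fuchsian representation is one example. Put $T=\operatorname{tr}u$, $\delta=\det u$ and $\theta=\eta^2/\mu\mu'$. On $C_N$ we have
$$Q_V=(1-Tz^r+\delta z^{2r})\Big(\theta+\frac{A}{1-\mu z}+\frac{A'}{1-\mu'z}\Big),$$
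where
$$A=-\frac{\eta|\mu-\eta|^2}{\mu-\mu'},\qquad A'=\frac{\eta|\mu'-\eta|^2}{\mu-\mu'},\qquad\theta+A+A'=1.$$
Here and below, a term with $\mu=\eta$ or $\mu'=\eta$ is read as zero. If $\mu\ne\eta$ then $\mu^n\ne1$, and likewise for $\mu'$.

Average over $C_N$. The left side gives $1$ if $\Delta\ge3$, and $1+\delta\theta$ if $\Delta=2$. On the right, the average of $z^i/(1-\mu z)$ is $1/(1-\mu^n)$ for $i=0$, and $\mu^{n-i}/(1-\mu^n)$ for $0<i\le n$. The result is
$$|\mu-\eta|^2X(\mu)=|\mu'-\eta|^2X(\mu'),\qquad X(\mu)=\frac{\mu^{n-2r}\det(\mu^r-u)}{1-\mu^n}.\tag{4.5.1}$$

*Suppose that $\Delta\ge3$.* Since $T/\sqrt\delta$ is real, $X(\mu)^2$ is a non-positive real multiple of $\delta\mu^{n-2r}$. If the two sides of (4.5.1) were non-zero, we would have $(\mu/\mu')^{n-2r}=1$. This is impossible, as $0<n-2r<c$. So both sides vanish.

In case (a), $\delta=(\mu\mu')^k$, and at least one of $\mu,\mu'$ differs from $\eta$. The assertions follow.

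In case (b), $\eta^2=\mu\mu'$, so neither $\mu$ nor $\mu'$ equals $\eta$. Thus $u$ has eigenvalues $\mu^r,\mu'^r$, in every twist of $V$. Their sum is non-zero, since $2r<c$. Hence $u=q_3^r$ in $H$. On $C_N$ we now have
$$Q_V=\det(1-q_3^rz^r)+(\mu+\mu'-2\eta)\,z\sum_{i<r}(\mu z)^i\sum_{i<r}(\mu'z)^i.$$
The coefficients of $1,z,\dots,z^{2r}$ are all non-zero, except perhaps that of $z^r$. As $\deg Q_V=2m<N$, there are at most $2k+1$ non-zero coefficients. So $r=k$.

Still in case (b), write $h=q_1^{le}$. Then $u=h^k=u^e$ in $H$. Hence $e\equiv1\pmod N$ and $\bar h=l$.

*Suppose that $\Delta=2$.* Then $r=k$, $n=2k$, and $c$ is odd. In case (b) we have $|\mu-\eta|=|\mu'-\eta|\ne0$, and (4.5.1) simplifies to
$$(1+\delta)(\mu^k+\mu'^k)=T\,(1+(\mu\mu')^k).$$
Apply this to all twists of $V$, and regard both sides as functions on $\hat H$. The left side involves the distinct elements $h^k$ and $u^2h^k$ with non-zero coefficients. The right side involves only $u$ and $uh^{2k}$. So $u=h^{\pm k}$ in $H$. After inverting $h$ and $q_3$ we have $u=h^k$, and $\bar h=l$ as before.

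In both cases we now have $\delta=(\mu\mu')^k$. So (4.5.1) becomes $(T-\mu^k-\mu'^k)B=0$, where
$$B=\frac{|\mu-\eta|^2\mu^k}{1-\mu^{2k}}-\frac{|\mu'-\eta|^2\mu'^k}{1-\mu'^{2k}}.$$
The equation $T=\mu^k+\mu'^k$ is preserved by twisting and by automorphisms of $\mathbb C$. We may thus assume that $\mu=ye^{i\pi/c}$ and $\mu'=ye^{-i\pi/c}$, and it suffices to find a twist with $B\ne0$.

Suppose there is none. Then neither $\mu$ nor $\mu'$ equals $\eta$ in any twist. Put $S_j=\sin(j\pi/c)$, $\vartheta=\eta/y$ and $W=y^{2k}$. Clearing denominators in $B=0$ gives
$$S_{k+1}(\vartheta^{-1}+\vartheta W)+S_{k-1}(\vartheta+\vartheta^{-1}W)=2S_k(1+W).$$
Twisting multiplies $\vartheta$ by $\omega(h/q_3)$ and $W$ by $\omega(u^2)$, and $u^2\ne1$ in $H$. So in each bracket on the left at most one term has non-zero average over $\hat H$. Since $k+1\le c$, averaging gives
$$2S_k\le S_{k+1}+S_{k-1}=2S_k\cos(\pi/c).$$
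This is false, as $S_k>0$. $\square$

**Proposition 4.6.** *We have $a_1=a_2=l\ge3$. Moreover, $u$ is conjugate in $\pi_1(Y)$ to $q_3^{k'}$, where $k'\equiv k\pmod{kN}$ and $k'\equiv\pm k\pmod c$.*

*Proof.* Since $F$ is a rational Seifert surface for $u$, the linking number of $u$ with $q_2$ is $\pm1/N$ modulo $1$. By 1.3 and Lemma 4.5 it is also $\pm ka_1/mN$. So $a_1/l\equiv\pm1\pmod N$, and similarly for $a_2$.

Let $V$ be a generic character, or a representation as in Lemma 4.5. Comparing values on $C_N\cup\{0\}$ gives
$$Q_V(t)=\det(1-ht^l)\,\frac{\det(1-q_3^kt^m)}{\det(1-q_3t^l)}.$$
So every eigenvalue $\lambda$ of $q_1$ satisfies one of two conditions: $\lambda^l$ is the eigenvalue of $h$, or $\lambda^m$ is an eigenvalue of $q_3^k$. Taking $d=1$, we find that $q_1^l=h$ or $q_1^m=q_3^k$ in $H$.

Now take $d=2$, and let $\lambda,\lambda'$ be the eigenvalues of $q_1$. If $q_1^l=h$ in $H$, taking determinants shows that when one eigenvalue satisfies the first condition, so does the other. If $q_1^m=q_3^k$ in $H$, the same is true of the second condition. In every case
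$$(\lambda/\lambda')^m\in\{1,(\mu/\mu')^k,(\mu/\mu')^{-k}\}.\tag{4.6.1}$$

Suppose that $a_1>l$. Then $a_1/l\ge N-1\ge7$, and $\rho_1^m$ has order $a_1/l$. We have $2/a_1+1/a_2+1/c<1$. Indeed, if $l\ge2$ the sum is at most $1/7+1/2+1/3$, and if $l=1$ then $a_2\ge7$. So the triangles with angles $j\pi/a_1,\pi/a_2,\pi/c$ are hyperbolic for $j=1,2$. Applying (4.6.1) to both gives $\rho_1^m=\rho_1^{\pm2m}$, a contradiction. Thus $a_1=l$, and likewise $a_2=l$. As $\Gamma_0$ is hyperbolic, $l\ge3$.

By Lemma 4.5, $u$ is elliptic in the Fuchsian representation. Its image lies in $\Gamma$, whose torsion elements are conjugate in $\Gamma_0$ to powers of $q_3$. Since $h\in\langle q_3\rangle$, it follows that $u$ is conjugate to some $q_3^{k'}$. The eigenvalues give $k'\equiv\pm k\pmod c$. Finally, $H/\langle q_3\rangle\cong\mathbb Z/l$, so $q_3$ has order $kN$ in $H$. Hence $k'\equiv k\pmod{kN}$. $\square$

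## 5. Mapping the fiber to the base orbifold

In this section we assume that $(\Delta,l,c)\ne(2,3,2k-1)$, and we shall reach a contradiction. Note that if $l=3$ then $c\ge2k+1$.

**5.1.** Let $M'$ be the exterior of $q_3$ in $Y$. Its group is $\langle q_1,q_2\mid q_1^l=q_2^l\rangle$. The class sending $q_1$ and $q_2$ to $1$ defines a fibration of $M'$, with monodromy of order $l$. The fiber $F_0$ is planar and has $l$ boundary components, since $\bar h=\bar q_3=l$. As $H_1(M')\cong\mathbb Z\oplus\mathbb Z/l$ and $|H|=l^2k^2\Delta$, each component of $\partial F_0$ is homotopic to $q_3^{\pm k^2\Delta}$ in the solid torus around $q_3$.

Cap off $F_0$ with $l$ cone points of order $c$. This gives an orbifold $\mathcal B$ with group $\Gamma$. Let $x_1,\dots,x_l\in\Gamma$ be the classes of the boundary components of $F_0$.

We call the components of $\partial F$ *holes*. By Proposition 4.6, and with a suitable orientation of $F_0$, the map $f_*$ sends each hole to a conjugate of some $x_j^e$, where
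$$ek\equiv1\pmod c.$$
We call $j$ the *color* of the hole. The monodromy permutes both the holes and the colors cyclically, so there are $k$ holes of each color.

Form a space $Z$ by attaching a $K(\mathbb Z/c,1)$ complex $Z_j$ to the $j$-th boundary component of $F_0$, for each $j$. The $l$-fold cyclic cover of $Y$ consists of $F_0\times S^1$ and $l$ solid tori. It maps to $Z$ by an extension of the projection to $F_0$. Lift $F$ to this cover and homotope $\partial F$ into the solid tori. We obtain a map $f\colon F\to Z$ that induces $f_*$ and sends $\partial F$ into $\bigcup Z_j$.

The group $H_2(M',\partial M')$ is generated by $[F_0]$. The homotoped surface $F$ represents $\pm(k'/k)[F_0]$, as one sees by comparing boundaries in the solid torus around $q_3$. Intersecting with a regular fiber shows that the degree of $f$ over $F_0$ is $\pm k'/k$. Hence
$$\deg f\equiv\pm1\pmod N.\tag{5.1.1}$$

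**Lemma 5.2.** *There is a decomposition $F=F_1\cup E_1\cup\dots\cup E_l$, in which $E_j$ is a disk containing the $k$ holes of color $j$, with the following property. The homomorphism $f_*$ is induced by a map that sends $F_1$ homeomorphically onto $F_0$ and sends $E_j$ into $Z_j$.*

*Proof.* Let $\Theta$ be a wedge of $l-1$ circles that is a spine of $F_0$. Consider maps transverse to $\Theta$ that induce $f_*$, send $\partial F$ into $\bigcup Z_j$, and have the same degree as $f$. Among them choose $f$ so that the graph $G=f^{-1}(\Theta)$ has as few vertices as possible, and then as few components as possible.

If an edge of $G$ were folded back by $f$, its two endpoints could be cancelled by a homotopy. So each component of $G$ is either a circle mapped into an edge of $\Theta$, or a covering graph of $\Theta$. Near a covering graph we may take $f$ to be a covering map, which either preserves or reverses orientation. Let $w$ be the sum of the unsigned degrees of these coverings.

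Cap off the holes to obtain a sphere, and call the components of the complement of $G$ *regions*. Each region maps into the component of $Z-\Theta$ containing some $Z_j$, and we give it color $j$. For a region $P$, let $\nu(P)$ be its number of holes. Let $\sigma(P)$ and $d(P)$ be the sums of the signed and unsigned degrees of its boundary circles, where circle components of $G$ count as $0$. Computing in $H_1(Z_j)$ gives
$$\nu(P)\equiv k\,\sigma(P)\pmod c.\tag{5.2.1}$$
Summed over the regions of any one color, $\nu$, $\sigma$ and $d$ give $k$, $\deg f$ and $w$ respectively.

A disk region bounded by a circle component of $G$ would have no holes, by (5.2.1) and the inequality $k<c$. It could then be removed. So every disk region has $d=|\sigma|\ge1$. Let $t_j$ be the number of disk regions of color $j$. Since $\chi(G)=-(l-2)w$, we have
$$2\le\sum_jt_j-(l-2)w.\tag{5.2.2}$$

Call a disk region with $d=1$ a *unit disk*. By (5.2.1), a unit disk has $\sigma=1$ and $\nu=k$, or else $\sigma=-1$, $\nu=k-1$ and $c=2k-1$. It suffices to prove that $w=1$. For then (5.2.2) provides a unit disk of each color, and it contains all the holes of that color.

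*Suppose that $l\ge4$.* We claim that $2t_j-w\le1$. This quantity is a sum over the regions of color $j$, in which a disk contributes $2-d$ and any other region contributes $-d$. So the claim is clear if there is at most one unit disk of color $j$.

Otherwise $k=2$, $c=3$, and two unit disks with $\sigma=-1$ contain both holes. Since $\deg f\ne-2$ by (5.1.1), some other region has $\sigma\ne0$. It has no holes, so $d\ge3$, and it contributes at most $-1$. This proves the claim.

Substituting in (5.2.2) gives $2\le2-(l-4)(w-1)/2$. So $2t_j-w=1$ for every $j$. By the preceding analysis, every region with $d>0$ is then a disk. Thus $G$ is connected and $w=|\deg f|$.

If a color has two unit disks, then $w=5$. If it has one, its other disks have $d=2$. Each of these needs a hole, and at most one hole is available, so $w\le3$. Since $N\ge16$, (5.1.1) gives $w=1$.

*Suppose that $l=3$*, so that $c\ge2k+1$. We claim that $3t_j-w\le2$, with equality only if $w=1$. Together with (5.2.2), this gives $w=1$. Here a disk contributes $3-d$ and any other region contributes $-d$.

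If there is a unit disk of color $j$, it contains all $k$ holes. Every other disk of that color then has $d\ge c\ge5$, and the claim follows.

Otherwise the only positive contributions come from disks with $d=2$. These have $\sigma=-2$ and $\nu=c-2k$, and each contributes $1$. Let $s$ be their number. We may assume $s\ge2$, which forces $c=2k+1$ because $c\equiv\pm1\pmod k$. Then (5.2.1) says that $\sigma(P)\equiv-2\nu(P)\pmod c$.

Since $\deg f\ne-2k$ by (5.1.1), some region $P$ of color $j$ has $\sigma(P)\ne-2\nu(P)$. It is not one of the $s$ disks, so
$$d(P)\ge c-2(k-s)=2s+1.$$
Therefore $3t_j-w\le s+(2-2s)<2$. $\square$

**Lemma 5.3.** *If $\gamma$ is a simple closed curve in $F$ and $f_*(\gamma)$ has finite order, then $\gamma$ can be isotoped off the curves $\partial E_j\cap F_1$.*

*Proof.* Put $\gamma$ in minimal position with these curves, and suppose that it meets them. The arcs of $\gamma\cap F_1$ are disjoint and essential. Their isotopy classes therefore extend to a triangulation of $\mathcal B$ whose vertices are the cone points; self-folded triangles are allowed. Lift this triangulation to the universal cover of $\mathcal B$, a plane. Then $\gamma$ determines an edge path there, which closes up because $f_*(\gamma)$ has finite order.

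We first measure how far this path turns at a vertex. Parametrize the $j$-th boundary circle of $F_0$ by $\mathbb R/\mathbb Z$, and each of its lifts by $\mathbb R/c\mathbb Z$. Consider an arc of $\gamma\cap E_j$. The positively directed boundary arc from its initial point to its terminal point has some length $a\in(0,1)$. Together the two arcs enclose $i$ holes, where $0<i<k$. In the cover, the displacement from the entry point to the exit point is $a-ei$ modulo $c$.

Write $c=kp\pm1$, where $p$ is a positive multiple of $\Delta$.

- If $c=kp+1$, then $e\equiv-p$, and the displacement $a+ip$ lies in $(p,c-p)$.
- If $c=kp-1$, then $e\equiv p$, and the displacement $a-ip$ lies in $(p-1-c,1-p)$.

So at each vertex, each side of the path contains at least one full turn around the cone point downstairs. It contains at least two full turns unless $\Delta=2$ and $c=2k-1$. In particular it contains at least two when $l=3$.

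Next we assign non-negative angles to the corners of the triangulation of $\mathcal B$, with sum at most $\pi$ in each triangle. If $l=3$, we can make the total at each cone point $2\pi/3$. For the standard triangulation use $\pi/3$ at every corner. For the self-folded one use $2\pi/3$ at each folded vertex and $\pi/6$ at the other corners.

If $l\ge4$, we can make the total at each cone point $\pi$. It suffices to match each cone point with a different incident triangle, and to put angle $\pi$ at one corresponding corner. To verify Hall's condition, take a set $S$ of cone points, and glue the triangles meeting $S$ along the edges that meet $S$. A component of the result may be the whole sphere, with $2l-4\ge l$ triangles. Otherwise it is a planar surface with boundary, containing some $s\ge1$ points of $S$ in its interior, and it has at least $2s-1\geq s$ triangles.

In the universal cover every vertex now has total angle at least $2\pi$, and the path makes an angle of at least $\pi$ on both sides at every vertex. A shortest closed subpath bounds a disk. All its interior angles, with at most one exception, are at least $\pi$, so its exterior angles sum to at most $\pi$. But the combinatorial Gauss–Bonnet formula says that they sum to at least $2\pi$. $\square$

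**Proposition 5.4.** *Under the hypotheses of 1.4, we have $\Delta=2$ and $m=3k$ for some $k\ge2$, and $Y$ has base orbifold $S^2(3,3,2k-1)$.*

*Proof.* The Euclidean case was settled in 4.3. In view of Proposition 4.6, it remains only to contradict the assumption made at the start of this section.

Let $\gamma_j$ be the outer boundary of $E_j$. By 4.1, $f_*(\varphi(\gamma_j))$ has finite order. By Lemma 5.3, $\varphi(\gamma_j)$ can be isotoped into $F_1$ or into some $E_i$. An essential non-peripheral curve in $F_1$ has infinite order in $\Gamma$, since $c\ge3$. So we may take $\varphi(\gamma_j)\subset E_i$. As it separates $k$ holes from the other $(l-1)k$, it is parallel to $\gamma_i$.

Thus $\varphi$ permutes the $\gamma_j$ up to isotopy. These curves are essential because $k\ge2$. So $M$ contains an essential torus, a contradiction. $\square$

**Remark 5.5.** When $(\Delta,l,c)=(2,3,2k-1)$, the conclusion of Lemma 5.3 is false. Here $e=2$, and a curve enclosing $k-1$ holes from each of $E_1$ and $E_2$ can have image $x_1^{-1}x_2^{-1}$, which has order $c$. The $c$-th power of the Dehn twist about this curve preserves $f_*$ but moves the $\gamma_j$. So this case would require information beyond the invariance of $f_*$.

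## 6. The distance bounds

**Theorem 6.1.** *Let $M$ be the exterior of a hyperbolic knot in $S^2\times S^1$, with meridian $\beta$. If $M(\alpha)$ is Seifert fibered, then $\Delta(\alpha,\beta)\le1$, unless $\Delta(\alpha,\beta)=2$ and, for some $k\geq2$, the knot is a braid with $3k$ strands and $M(\alpha)$ has base orbifold $S^2(3,3,2k-1)$.*

*Proof.* Suppose that $\Delta(\alpha,\beta)\ge2$. By 1.2, the hypotheses of 1.4 hold, and the knot is a braid with $m$ strands. Now apply Proposition 5.4. $\square$

**Theorem 6.2.** *Let $M$ be a hyperbolic knot manifold with $M(\beta)\cong P^3\#P^3$. If $M(\alpha)$ is small Seifert, then $\Delta(\alpha,\beta)\le1$.*

*Proof.* Suppose that $\Delta=\Delta(\alpha,\beta)\ge2$. By 1.2, $Y=M(\alpha)$ has infinite fundamental group, and $M$ has a planar semi-fiber with $2\ell\ge4$ boundary components. A slope dual to $\beta$ maps to the $\ell$-th power of a generating translation of the infinite dihedral group $\pi_1(M(\beta))$. So $\pi_1(Y)$ surjects onto the dihedral group $D$ of order $2n$, where $n=\ell\Delta\ge4$.

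The element $h$ is central, so it maps to a rotation. Any two of the $q_i$ generate, and the product of the three standard generators of $\Gamma_0$ is trivial. Hence exactly two of the $q_i$ map to reflections, say $q_1$ and $q_2$. As $h$ is a power of $q_1$, it maps to $1$. Therefore $a_1$ and $a_2$ are even, and $q_3$ maps to a generator of the rotation subgroup.

Pass to the double covers $\tilde M$ and $\tilde Y$ given by the rotation subgroup. Use the character that sends the generating rotation to a primitive $n$-th root of unity $\zeta$. We compute the absolute value of the torsion of $\tilde Y$ in two ways.

The manifold $\tilde M$ is fibered, and its monodromy permutes the boundary components of the fiber in two $\ell$-cycles. So its torsion is $(1-\zeta^\ell)^2/(1-\zeta)^2$. The cores of the two filling tori map to $\zeta^{\pm\ell v}$, where $v$ is prime to $\Delta$.

On the other hand, $\tilde Y$ has base orbifold $S^2(a_1/2,a_2/2,a_3,a_3)$. The character is trivial on the first two fibers. It sends the last two to $\zeta^{\pm q}$, where $q$ is prime to $n$. The exterior of the last two is the union, along an acyclic torus, of two manifolds like $A$ in Lemma 2.3. Their torsions are $a_1/2$ and $a_2/2$. Hence
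$$\frac{|1-\zeta^\ell|^2}{|1-\zeta|^2\,|1-\zeta^{\ell v}|^2}=\frac{a_1a_2}{4\,|1-\zeta^q|^2}.$$
It follows that the integer $a_1a_2/4$ is an algebraic unit. So $a_1=a_2=2$ and $\pi_1(Y)$ is finite, a contradiction. $\square$

**Corollary 6.3.** *Every non-hyperbolic surgery on a hyperbolic knot in $S^2\times S^1$ has distance at most $2$ from the meridian.*

*Proof.* By geometrization, the surgered manifold is reducible, toroidal or Seifert fibered. The distance is at most $1$ in the first case [12], and at most $2$ in the second [16]. The third is covered by Theorem 6.1. $\square$

The bound is attained by toroidal surgeries; see the table of distances in [9].

**Corollary 6.4.** *Let $M$ be a hyperbolic knot manifold. If $M(\beta)$ is reducible and $M(\alpha)$ is not hyperbolic, then $\Delta(\alpha,\beta)\le4$. If $\beta$ is not a strict boundary slope, then $\Delta(\alpha,\beta)\le3$.*

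*Proof.* For strict $\beta$ this is [3, Theorem 1.7], together with geometrization. Otherwise $M(\beta)$ is $S^2\times S^1$ or $P^3\#P^3$. If $M(\alpha)$ is reducible or toroidal, the distance is at most $3$ by [12], [17] and [21]. In the remaining case $M(\alpha)$ is small Seifert or has finite fundamental group, and we apply Theorem 6.1, Theorem 6.2 or 1.2(b). $\square$
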